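\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\newtheorem{sstep}{Step}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\rR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Mbar}{\overline{M}}
\title{\bf A universal growth law for Gopakumar-Vafa invariants via wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A curve class of degree $d$ on a Calabi-Yau 3-fold has finitely many non-zero Gopakumar-Vafa invariants $n_g$. The largest genus $G$ which occurs can be of order $d^2$. We show that, on every projective Calabi-Yau 3-fold and in every curve class, $G$ alone determines the size of these invariants. Apart from $O(d^{2-\epsilon})$ values of $g\le G$, they are non-zero, alternate in sign, and satisfy $\log|n_g|=\log\binom{G+g}{2g}+O(d^{2-\epsilon})$. The proof uses wall-crossing of weak stability conditions. It also shows that the generating series of rank zero Donaldson-Thomas invariants converge on the unit disc.
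\end{abstract}

\section{Introduction}
Wall-crossing in the derived category identifies different curve counting theories on a Calabi-Yau 3-fold, as in the DT/PT correspondence of Toda~\cite{To1} and Bridgeland~\cite{Bri}. Here we use it to find out how large the resulting invariants are. In high genus the answer is a law which does not depend on the 3-fold.

\subsection{Gopakumar-Vafa invariants}
Throughout, $X$ is a smooth complex projective 3-fold with $K_X=0$ and $H^1(\oO_X)=0$, of arbitrary Picard number. We fix an ample divisor $H$. The degree of a numerical curve class $\beta$ is $d=H\beta$. Let $P_{n,\beta}$ be the stable pair invariants~\cite{PT} and $\GW_{g,\beta}$ the Gromov-Witten invariants, and put
$$Z=\sum_{n,\beta}P_{n,\beta}(-q)^nQ^\beta=\sum_\beta Z_\beta(q)Q^\beta.$$
By theorems of Pardon~\cite{Par}, Ionel-Parker~\cite{IP} and Doan-Ionel-Walpuski~\cite{DIW}, there are integers $n_{g,\beta}$, zero for $g\gg0$, such that with $q=e^{iu}$,
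\begin{align}\label{GV}
\log Z=\sum_{g,\beta\ne0}\GW_{g,\beta}u^{2g-2}Q^\beta
=\sum_{g,\beta\neq 0}\sum_{k\ge1}\frac{n_{g,\beta}}{k}(2-q^k-q^{-k})^{g-1}Q^{k\beta}.
\end{align}
These are the Gopakumar-Vafa invariants. We define the \emph{top genus} $G(\beta)$ to be the largest $g$ with $n_{g,\beta}\ne0$, or $0$ if there is none. We also set
$$f_\beta(q)=\sum_{g\ge1}n_{g,\beta}(2-q-q^{-1})^{g-1}\in\mathbb{Z}[q^{\pm1}].$$

\subsection{Rank zero Donaldson-Thomas invariants}
For a divisor class $S$, consider the Chern characters
$$v(\beta,n)=(-1,0,\beta,-n),\qquad w(S,\beta,n)=v(\beta,n)+e^S.$$
Every 2-dimensional sheaf has Chern character $w=w(S,\beta,n)$ with $S$ effective. Let
$$\Omega(w)=\Omega(S,\beta,n)\in\mathbb{Q}$$
be the generalized Donaldson-Thomas invariant counting $H$-slope semistable sheaves of class $w$ (see~\cite[Section~4]{FT0}). It is unchanged by tensoring with $\oO_X(H)$, and vanishes for $n\ll0$.

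\subsection{Main theorem}
\begin{thm}\label{main}
There are $\epsilon,C>0$, depending only on $(X,H)$, such that the following holds for every class $\beta$ of degree $d>0$, with $G=G(\beta)$.

(i) For all $0\le g\le G$ we have $|n_{g,\beta}|\le\binom{G+g}{2g}\exp(Cd^{2-\epsilon})$.

(ii) For all $0\le g\le G$ with at most $Cd^{2-\epsilon}$ exceptions, we have
$$|n_{g,\beta}|\ge\binom{G+g}{2g}\exp(-Cd^{2-\epsilon}),\qquad n_{g,\beta}\,n_{g+1,\beta}<0.$$
\end{thm}

The sum of the above binomial coefficients is a Fibonacci number, and consecutive ones differ by a factor polynomial in $G$. After decreasing $\epsilon$, we deduce the following.

\begin{cor}
If some $n_{g,\beta}$ is non-zero, then
$$\log\sum_g|n_{g,\beta}|=2G(\beta)\log\frac{1+\sqrt5}{2}+O(d^{2-\epsilon}).$$
\end{cor}

These statements have content when $G(\beta)$ is much larger than $d^{2-\epsilon}$. The next result produces classes with $G(\beta)$ of order $d^2$ on every $X$. For those classes it also gives the exact asymptotics.

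\begin{thm}\label{ray}
Some invariant $\Omega(S,\beta_0,n_0)$ is non-zero. Choose one with $p=H^2S$ minimal, and with $n_0$ minimal for the given $S,\beta_0$. Put
$$\beta_k=\beta_0+kSH,\qquad h(q)=\sum_{j\ge0}\Omega(S,\beta_0,n_0+j)q^j.$$
Then $G=G(\beta_k)$ equals $pk^2/2+O(k)$. For any $\theta>0$, uniformly in $\theta G\le g\le G$ as $k\to\infty$, we have
$$n_{g,\beta_k}=(-1)^{g+\chi(\oO_X(S))+S\beta_k}\,G\binom{G+g-2}{2g-2}\bigl((1+q)h(q)+o(1)\bigr),\quad q=\frac{G-g}{G+g}.$$
\end{thm}

Both theorems rest on the following estimate. Here $\|f\|$ is the sum of the absolute values of the coefficients of a Laurent polynomial. For $w=(0,S,\gamma,m)$ we put $j(w)=(H\gamma)^2/(2H^2S)-m$.

\begin{thm}\label{growth}
There is $\epsilon>0$ with the following properties.

(i) We have $\|f_\beta\|\le\exp(Cd^{2-\epsilon})$ and $|P_{n,\beta}|\le(|n|+2)^{Cd}\exp(Cd^{2-\epsilon})$.

(ii) If $\ch_1(w)=S$, then $|\Omega(w)|\le\exp(C_S(|j(w)|+1)^{1-\epsilon})$. In particular every series $\sum_n\Omega(S,\beta,n)q^n$ converges for $0<|q|<1$.
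\end{thm}

The S-duality conjecture predicts that rank zero generating series are mock modular forms. Part (ii) shows that they are at least holomorphic on the upper half plane; we do not prove modularity. Our $\epsilon$ is small, whereas black hole entropy suggests the exponent $3/2$ in (i).

\subsection{Idea of the proof of Theorem~\ref{main}}
After dividing by a binomial coefficient, the numbers $(-1)^gn_{g,\beta}$ are values of one holomorphic function on a half plane. This function is bounded by $\|f_\beta\|$ and takes a non-zero integer value at the top genus. If $\log\|f_\beta\|=o(G)$, such a function is rarely small. So the main task is Theorem~\ref{growth}, and its proof has three parts.
\begin{itemize}
\item We bound $\GW_{g,\beta}$ by $(g+d+1)^{C(g+d)}$. This controls $d^{2-\epsilon}$ derivatives of $f_\beta$ at $q=1$, which is too few for a polynomial of degree about $d^2$.
\item Wall-crossing expresses the coefficients of $Z_\beta$ with very negative exponent through rank zero invariants. By periodicity under $\otimes\oO_X(H)$, the main terms satisfy $q$-difference equations. We build one operator which kills all of them. What remains is concentrated in a short range of exponents, so the known derivatives suffice.
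\item The error terms involve rank zero invariants, which we recover from stable pair invariants by a triangular system. This closes an induction.
\end{itemize}

The growth of Gopakumar-Vafa invariants has been studied in physics since Katz-Klemm-Vafa~\cite{KKV}. Numerical results for one-parameter models are in~\cite{HKMT,AKP}. Alexandrov-Klemm-Pioline~\cite{AKP} record the expectation, for those models, that no invariant vanishes below the top genus. Theorem~\ref{main} gives this on every $X$, up to $O(d^{2-\epsilon})$ exceptions. Upper bounds for the top genus are proved in~\cite{LR,AFKPS,LLPZ}.

The relation between stable pairs and rank zero invariants is due to Toda~\cite{To2} and Feyzbakhsh-Thomas~\cite{FTS,FT0,FT1}. For Picard number one, an explicit form near the top genus is in~\cite{AFKPS}. We depend on the Bogomolov-Gieseker type inequality of Li-Liu-Perry-Zhao~\cite{LLPZ}. Bounds for Gromov-Witten invariants were obtained by Zinger~\cite{Zin} for projective spaces, and by McLean~\cite{McL} in genus zero for all projective varieties. Like McLean, we compare the target with a projective space.

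\subsection{Content of the paper}
Section~\ref{sec:wall} sets up the wall-crossing formula. Section~\ref{sec:main} deduces Theorems~\ref{main} and~\ref{ray} from Theorem~\ref{growth}, which is proved in Section~\ref{sec:growth}. The bound on Gromov-Witten invariants is proved in Section~\ref{sec:GW}.

\subsection{Notation and convention}
All classes are numerical, and we fix a norm $\|\cdot\|$ on $H^{2*}(X,\mathbb{R})$. An effective curve or divisor class has norm at most a constant times its degree. The letter $C$ denotes constants which may change from line to line. For $v=(r,S,\gamma,m)$ we write
$$p(v)=H^2S,\qquad d(v)=H\gamma,\qquad m(v)=m.$$
The \emph{slope} of a rank zero class $w$ is $d(w)/p(w)$, and its \emph{twists} are the classes $e^{kH}w$ with $k\in\mathbb{Z}$. We put $\chi_S=\chi(\oO_X(S))$.

We may replace $H$ by a multiple; in Theorem~\ref{ray} one splits $k$ into residue classes. So we assume that $H$ is twice a very ample divisor.

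\section{Weak stability conditions and wall-crossing}\label{sec:wall}
\subsection{First estimates}
The following is proved in Section~\ref{sec:GW}.

\begin{prop}\label{GWbound}
We have $|\GW_{g,\beta}|\le N^{CN}$, where $N=g+d+1$.
\end{prop}

Let $Z^0$ be the exponential of the $g=0$ part of the last sum in (\ref{GV}). Put
$$Y=1/Z^0=\sum Y_\beta Q^\beta,\qquad L=YZ=\sum L_\beta Q^\beta.$$
The functions $Z_\beta,Y_\beta,L_\beta$ are invariant under $q\leftrightarrow1/q$, and $L_\beta$ is a Laurent polynomial. The poles of $Z_\beta$ and $Y_\beta$ in $\mathbb{C}^*$ are roots of unity, of pole order at most $2\lfloor d/k\rfloor$ at a primitive $k$-th root.

A Cohen-Macaulay curve of degree $d$ has Euler characteristic at least $-d^2/2$. Hence $Z_\beta$ and $L_\beta$ have poles of order at most $d^2/2$ at $q=0$, and $G(\beta)\le d^2/2+1$.

Proposition~\ref{GWbound} gives $|n_{0,\beta}|\le(2d)^{Cd}$. A class of degree $d$ has at most $C^d$ decompositions into effective classes. Exponentiating, we see that the coefficient of $q^nQ^\beta$ in $Z^0$ or $Y$ is zero for $n<0$, and at most $((n+2)d)^{Cd}$ in absolute value otherwise. In the same way (\ref{GV}) gives
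\begin{align}\label{moment}
|(q\partial_q)^kL_\beta(1)|\le(k+d+1)^{C(k+d)}.
\end{align}

\begin{lem}\label{lagrange}
Let $f=\sum_{|n|\le T}a_nq^n$ and $2\le W\le T$. Then
$$\|f\|\le T^{CW}\Bigl(\max_{k\le2W}|(q\partial_q)^kf(1)|+\max_{|n|\ge W}|a_n|\Bigr).$$
\end{lem}
\begin{proof}
For $|n|<W$ let $R(t)=\prod(t-i)/(n-i)$, the product being over integers $i\ne n$ with $|i|<W$. Then $a_n=(R(q\partial_q)f)(1)-\sum_{|t|\ge W}R(t)a_t$. The coefficients of $R$, and its values on $[-T,T]$, are bounded by $T^{CW}$.
\end{proof}

Taking $W=T=2d^2$ gives the crude bound
\begin{align}\label{crude}
\|L_\beta\|\le\exp(Cd^2\log2d).
\end{align}

\subsection{Tilt stability}
For $\alpha>0$ and $b\in\mathbb{R}$ we use the weak stability condition of~\cite{BMT,BMS} with slope function
$$\nu_{\alpha,b}=\frac{H\ch_2^{b}-\alpha^2H^3\ch_0/2}{H^2\ch_1^{b}},\qquad\ch^b=e^{-bH}\ch.$$
For a class of rank $r$ put $\Delta=p^2-2H^3rd$. We need the following known facts.
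\begin{itemize}
\item[(T1)] \cite{BMT,BMS} Semistable objects have $\Delta\ge0$. A semistable object with $\nu_{\rho,s}=0$ stays semistable along the semicircle $\alpha^2+(b-s)^2=\rho^2$. Hence $p-bH^3r\ge0$ for $|b-s|\le\rho$.
\item[(T2)] \cite[Theorem~1.1]{LLPZ} A semistable object with $\nu_{\rho,s}=0$ satisfies
$$\ch_3^s\le\frac{\rho^2}{6}H^2\ch_1^s+C\sqrt\Delta.$$
\item[(T3)] \cite[Section~4]{FT0} Semistable objects of finite slope are counted by generalized Donaldson-Thomas invariants, which obey the Joyce-Song wall-crossing formula.
\item[(T4)] \cite[Section~3]{To2}, \cite[Appendix~A]{FT1} For $\alpha\gg0$, the semistable objects of finite slope and of rank $0$, $1$, $-1$ are respectively the slope semistable 2-dimensional sheaves, the torsion free sheaves, and the shifted derived duals of stable pairs tensored with line bundles. The invariant of $e^Sv(\beta,n)$ is then $tP_{n,\beta}$, where $t=|H^2(X,\mathbb{Z})_{\rm tors}|$.
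\end{itemize}

\subsection{Semistable objects of rank zero}
\begin{lem}\label{rank0}
Let $w=(0,S,\gamma,m)$ with $\Omega(w)\ne0$, and write $p=p(w)$, $d=d(w)$. Then
$$j(w)\ge-Cp^5,\qquad\|\gamma-(d/p)SH\|\le Cp^3\sqrt{|j(w)|+1}.$$
\end{lem}
\begin{proof}
Both statements are invariant under twists, so assume $0\le d<p$. Let $F$ be a slope semistable sheaf of class $w$. Then $\chi(F)=-j(w)+O(p)$. Let $A$ run through a fixed basis of divisor classes. For $k\in\mathbb{Z}$, the sheaf $F(kA)$ embeds into $F(C|k|H)$. The Le Potier-Simpson estimate~\cite[Section~3.3]{HL} therefore gives
$$h^0(F(kA))\le Cp(|k|+p^2)^2.$$
Applied to $\mathcal{E}xt^1(F,\oO_X)$, it gives the same bound for $h^2(F(kA))$. By Riemann-Roch,
$$-j(w)+kA\gamma\le Cp(|k|+p^2)^2.$$
Now take $k=0$, and then $k=\pm(p^2+\lceil\sqrt{|j(w)|}\rceil)$.
\end{proof}

The proof of the next lemma follows~\cite{FTS}.

\begin{lem}\label{nonzero}
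We have $\Omega(e^{kH}-1)\ne0$ for $k\gg0$.
\end{lem}
\begin{proof}
The walls are semicircles centered at $k/2$. By (T2) there are no semistable objects unless the radius satisfies $\rho\ge k/2-O(1/k)$. Consider the factors on such a wall, and apply (T1) at $b=k/2\pm\rho$. Since $p$ is integral, there are exactly two factors, of ranks $1$ and $-1$, with $p=kH^3$ and $p=0$. The same inequalities show that neither has a wall of radius at least $\rho$.

By (T4) their classes are $e^{kH+T}(1,0,-\beta_1,-n_1)$ and $e^Tv(\beta_2,n_2)$, where $H^2T=0$ and the $\beta_i$ are effective or zero. Comparing Chern characters gives
$$kHT=\beta_1-\beta_2,\qquad n_1+n_2+kH\beta_1=0.$$
Also $H\beta_2-HT^2/2=H^3(k^2/4-\rho^2)/2$ is bounded, and $HT^2\le0$. So the $\beta_i$ are bounded and the $n_i$ are bounded below. For $k\gg0$ this forces $T=0$, $\beta_i=0$ and $n_i=0$. There is thus a single wall, and (T3) gives $\Omega(e^{kH}-1)=\pm t^2\chi_{kH}$.
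\end{proof}

\subsection{Walls for stable pairs}
Let $D$ be a large real number, and put
$$M=D^\epsilon,\qquad s_0=DM^{-10},\qquad x_0=\tfrac34s_0.$$
We write $O^*(x)$ for a quantity bounded by $M^Ax$ for large $D$, where $A$ depends only on $(X,H)$. Only finitely many such exponents $A$ occur in the paper. We choose $\epsilon>0$ so small that $M^A\le D^{1/10}$ for all of them and for $A=100$.

Call a class $v$ of rank $-1$ \emph{admissible} if $S=-\ch_1(v)$ is effective or zero, and
$$H^2S\le3M^{10},\qquad s_0H^2S+d(v)\le2D.$$
For $s\ge s_0$, define $\rho>0$ by $\nu_{\rho,s}(v)=0$. Explicitly, $\rho^2=s^2+2(sp(v)-d(v))/H^3$. Let $J_s(v)$ be $1/t$ times the invariant of $v$ at $(\rho,s)$. We denote its one-sided limits in $s$ by $J_{s\pm}(v)$.

\begin{lem}\label{walls}
Let $v$ be admissible and $s\ge s_0$.

(i) If $v$ has a semistable object at $(\rho,s)$, then
$$d(v)\ge-O^*(1),\qquad m(v)\le\tfrac23s\,d(v)+O^*(s).$$

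(ii) We have
\begin{align}\label{jump}
J_{s+}(v)-J_{s-}(v)=\sum_{k\ge1}\ \sum_{v=v_0+w_1+\dots+w_k}c\cdot J_{s+}(v_0)\prod_{i=1}^k\Omega(w_i).
\end{align}
Here $v_0$ is admissible, the $w_i$ have rank zero and slope $s$, and $c$ is $\pm1/k!$ times a product of $k$ Euler pairings of partial sums. For $k=1$ we have $c=(-1)^{\chi-1}\chi$ with $\chi=\chi(w_1,v)$.

(iii) If $v=e^Sv(\beta,n)$ and $s\ge2H\beta$, then $J_{s+}(v)=P_{n,\beta}$.
\end{lem}
\begin{proof}
(i) The first inequality is $\Delta\ge0$. The second follows from (T2), which reads
$$m\le\tfrac23sd+\frac{p(sp-d)}{3H^3}+C\sqrt\Delta.$$

(ii) We may assume $\Delta(v)\ge0$, so $b=s-\rho$ is $O(M^{10})$. The numbers $p-bH^3r$ of the factors are non-negative and have sum $O(M^{10})$. By (T1), a factor of positive rank would contribute at least $2\rho$. So one factor $v_0$ has rank $-1$, and the others have rank zero with $\sum p(w_i)=O(M^{10})$. For the same reason the $w_i$ have no walls of radius at least $\rho$. They are therefore counted by $\Omega(w_i)$.

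Since $d(w_i)\ge s_0p(w_i)$, the class $v_0$ satisfies the second admissibility inequality. It satisfies the first because $d(v_0)\ge-O^*(1)$. Rank zero semistability does not change at the wall. So in the Hall algebra, the rank $-1$ elements on the two sides are conjugate under the exponential of the rank zero element. This gives (T3) the stated form.

(iii) By (i), a non-zero term at $s'>s$ needs $d(v)\ge s'-O^*(1)$, which fails. Now use (T4).
\end{proof}

Define
$$\uU=\{(\beta,n):H\beta\ge s_0,\ -n\ge x_0H\beta\}.$$
Let $(\beta,n)\in\uU$ with $H\beta\le2D$. By (i), the class $v=v(\beta,n)$ has no semistable objects at $s_0$. Hence
\begin{align}\label{WCF}
P_{n,\beta}=\sum_{s>s_0}\ \sum_{k\ge1}\ \sum_{v=v_0+w_1+\dots+w_k}c\cdot J_{s+}(v_0)\prod_{i=1}^k\Omega(w_i).
\end{align}
Consider a term with $k=1$ and $v_0=e^Sv(\beta',n')$, and suppose that $s\ge2H\beta'$. We call it a \emph{linear term}. By Riemann-Roch, it contributes
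\begin{align}\label{linear}
(-1)^{n'}P_{n',\beta'}\cdot(-1)^{\chi_S-S\beta_1-1}(\chi_S-S\beta_1-n_1-S\beta')\,\Omega(S,\beta_1,n_1)
\end{align}
to $(-1)^nP_{n,\beta}$, where $\beta_1=\beta-\beta'$ and $n_1=n-n'+S\beta'$.

\section{Proof of the Main Theorem}\label{sec:main}
In this section we assume Theorem~\ref{growth}.

\subsection{Proof of Theorem~\ref{main}}
The invariants $n_{0,\beta}$ and $n_{1,\beta}=f_\beta(1)$ satisfy (i). So assume $G\ge2$, and put $n=G-1$. Write $f_\beta=a_0+\sum_{m=1}^na_m(q^m+q^{-m})$. The Chebyshev expansion is
$$q^m+q^{-m}=\sum_{k=0}^m(-1)^kT(m,k)(2-q-q^{-1})^k,\quad T(m,k)=\frac{2m}{m+k}\binom{m+k}{2k}.$$
We have $T(i-1,k)=\frac{i-1}{i}\cdot\frac{i-k}{i+k-1}T(i,k)$. Hence for $1\le k\le n$,
\begin{align}\label{phi}
n_{k+1,\beta}=(-1)^kT(n,k)\,\phi(k-\tfrac12),\qquad
\phi(z)=\sum_{m=1}^na_m\frac mn\prod_{i=m+1}^n\frac{i-\frac12-z}{i-\frac12+z}.
\end{align}
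Each factor in the product has absolute value at most one for $\Rea z\ge0$. Thus $|\phi|\le e^\Lambda$ on this half plane, where $\Lambda=Cd^{2-\epsilon}$. The numbers $T(G-1,g-1)$ and $\binom{G+g}{2g}$ agree up to a factor $G^{O(1)}$, so (i) follows.

At $z_0=n-\frac12$ we have $|\phi(z_0)|=|n_{G,\beta}|\ge1$. Factor out the zeros $\zeta$ of $\phi$ in the open half plane, with multiplicity:
$$\Lambda-\log|\phi(z)|=u(z)+\sum_\zeta\mathcal{G}(z,\zeta),\qquad
\mathcal{G}(z,\zeta)=\frac12\log\Bigl(1+\frac{4\Rea z\Rea\zeta}{|z-\zeta|^2}\Bigr).$$
Here $u$ is harmonic and non-negative. The left hand side is at most $\Lambda$ at $z_0$.

Put $R=\sqrt{\Lambda z_0}=O(d^{2-\epsilon/2})$. Call a zero \emph{central} if $\Rea\zeta\ge R/2$ and $|\zeta|\le2z_0$. A central zero has $\mathcal{G}(z_0,\zeta)\ge R/(Cz_0)$. So there are at most $C\Lambda z_0/R=CR$ of them.

Let $z\in[R,z_0]$ have distance more than one from every central zero. Harnack's inequality gives $u(z)\le(z_0/z)u(z_0)$. A central zero has $\mathcal{G}(z,\zeta)\le\log3z_0$. Any other zero has $|z-\zeta|\ge z/2$, hence $|z_0-\zeta|\le(3z_0/z)|z-\zeta|$, and so
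$$\mathcal{G}(z,\zeta)\le9(z_0/z)\,\mathcal{G}(z_0,\zeta).$$
Altogether $\log|\phi(z)|\ge-CR\log2d$. If moreover $z+1\le z_0$, then $\phi$ is real and has no zero on $[z,z+1]$.

These conditions hold at $z=k-\frac12$ for all but $O(R)$ values of $k$. By (\ref{phi}), this proves (ii) with a smaller $\epsilon$. \qed

\subsection{Proof of Theorem~\ref{ray}}
The first assertion is Lemma~\ref{nonzero}. Fix a small $\delta>0$. Constants may now depend on $S,\beta_0,n_0$.

Let $\beta$ be any class of large degree $d$, let $-n\ge d^2/4p$, and apply (\ref{WCF}) with $D=d$. In a non-zero term put $p'=\sum p(w_i)$ and $e=d(v_0)$. Then $p'\ge p$ and $s=(d-e)/p'$. Lemmas~\ref{rank0} and~\ref{walls} give
$$-n\le\frac{s(d-e)}2+\frac{2se}3+o(d^2)\le\frac{d^2-\frac23de}{2p'}+o(d^2).$$
So $Z_\beta$ has a pole of order at most $d^2/2p+o(d^2)$ at $q=0$. Moreover, if $-n\ge(1-2\delta)d^2/2p$, then only linear terms occur, with $p(w_1)=p$ and $e\le4\delta d$.

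Define $m_k$ by $e^{kH}w(S,\beta_0,n_0)=w(S,\beta_k,-m_k)$. Then $m_k=pk^2/2+O(k)$. Let $d=H\beta_k$, and let $c_j$ be the coefficient of $q^{j-m_k}$ in $f_{\beta_k}$. We claim that
\begin{align}
c_j&=(-1)^{\chi_S-S\beta_k-1}(\chi_S-S\beta_k+m_k-j)\,\Omega(S,\beta_0,n_0+j)&&(j<k/2),\label{cj1}\\
|c_j|&\le e^{o(1)j}&&(j\ge k/2),\label{cj2}
\end{align}
where $o(1)\to0$ as $k\to\infty$, uniformly in $j$.

For $j\ge\delta m_k$, the claim follows from Theorem~\ref{growth}~(i). Let $j<\delta m_k$. By the bound on pole orders, multiple covers do not contribute, so $c_j$ is a coefficient of $\log Z$. By the same bound, any product $\prod Z_{\beta^{(i)}}$ which contributes has one factor of degree at least $(1-2\delta)d$. The previous paragraph applies to that factor.

Thus $c_j$ is a sum of products of the following form. One factor is $\Omega(w')$, where $w'=w(S',\beta_k-\beta',n')$ and $H^2S'=p$. The others are an Euler pairing, a rational number of absolute value at most one, and stable pair invariants of total class $\beta'$. Writing $e=H\beta'$, we have $e\le7\delta d$ and $n'\le j-m_k+Ce^2$.

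In particular $j(w')\le C\delta d^2$. If $S'\ne S$, then $(S-S')H\ne0$ by hard Lefschetz. For small $\delta$ this contradicts the second inequality of Lemma~\ref{rank0}. Hence $S'=S$, and
$$-C\le j(w')\le j-ek+Ce^2+C.$$
The term with $e=0$ is the right hand side of (\ref{cj1}). Terms with $e>0$ require $j\ge ek/2$. By Theorem~\ref{growth}, the terms with a given $e$ sum to at most
$$\exp\bigl(C(|j|^{1-\epsilon}+e^{2-\epsilon}+(e+1)\log k)\bigr).$$
This proves the claim.

By (\ref{cj1}) we have $G=m_k+1$. In (\ref{phi}) at $z=g-\frac32$, the coefficient of $c_j$ is non-negative and at most $\bigl(\frac{G-g}{G+g-3}\bigr)^j$. For fixed $j$ it equals $q^j+o(1)$. Since $g\ge\theta G$, dominated convergence applies, by (\ref{cj2}) and Theorem~\ref{growth}~(ii). We get
$$\phi(g-\tfrac32)=(-1)^{\chi_S-S\beta_k-1}G\,(h(q)+o(1)).$$
Finally $T(G-1,g-1)=(1+q+o(1))\binom{G+g-2}{2g-2}$. \qed

\section{The growth estimate}\label{sec:growth}
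In this section $D$ is always sufficiently large.

\subsection{Heights}
Put $E=DM^{-5}$, $\lambda=DM^{-1}$ and $\varrho=DM^{-30}$. Define
$$B(x)=\begin{cases}0,&x\le0,\\M^4x^2/4,&0\le x\le2E,\\\lambda(x-E),&x\ge2E.\end{cases}$$
This function is convex and $\lambda$-Lipschitz. For $x,y\ge r\ge0$ we have
\begin{align}\label{gain}
B(x)+B(y)\le B(x+y)-\Gamma(r),\qquad\Gamma(r)=B(2r)-2B(r).
\end{align}
Note that $\Gamma(r)=M^4r^2/2$ for $r\le E$, and $\Gamma(2E)=\lambda E$.

Let $\sS$ be the set of effective divisor classes with $0<H^2S\le3M^{10}$. It has $O^*(1)$ elements, and the classes $SH$ are distinct by hard Lefschetz. So there is a real divisor class $\ell$ with $\|\ell-H\|\le M^{-70}$, and $0<\eta<1/4$ with $1/\eta=O^*(1)$, such that the numbers
$$a(S)=\ell SH,\qquad S\in\sS,$$
differ pairwise by at least $\eta$. The purpose of $\ell$ is to break ties between divisors of equal degree. The \emph{height} of an effective curve class $\beta$ is $\ell\beta$.

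Put $\zeta=\eta/100$ and $x_1=x_0+M^{11}/\zeta$. For $(\beta,n)\in\uU$ define
$$\Phi(\beta,n)=\ell\beta+\psi\Bigl(\frac{-n}{H\beta}\Bigr),\qquad\psi(x)=\frac\zeta2\max(x_1-x,0)^2.$$
We have $0\le\psi\le O^*(1)$ on $[x_0,\infty)$. Call a rank zero class $w$ \emph{visible} if $\Omega(w)\ne0$ and it has a twist $w(S,\beta,n)$ with
$$S\in\sS,\qquad(\beta,n)\in\uU,\qquad H\beta\le3D.$$
Its \emph{height} $\hgt(w)$ is the minimum of $\Phi(\beta,n)$ over all its twists with $(\beta,n)\in\uU$.

By Lemma~\ref{rank0}, a twist as in the definition has $\|\beta\|\le CM^{30}D$. So there are finitely many visible classes up to twist. We also get $|\ell\beta-H\beta|\le\varrho$ for such $\beta$, and for effective $\beta$ of degree at most $3D$.

\begin{prop}\label{ind}
(I) If $\beta$ is effective and $\ell\beta\le D$, then $\|L_\beta\|\le e^{B(\ell\beta)}$.

(II) If $w$ is visible and $\hgt(w)\le D$, then $|\Omega(w)|\le e^{B(\hgt(w))}$.
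\end{prop}

We prove both statements by one induction on the height. At equal heights (I) is treated first. Since $Z=Z^0L$ and $B(e)\ge M^4e/8$ for $e\ge1/2$, statement (I) in heights up to $\ell\beta$ implies
\begin{align}\label{PTbound}
|P_{n,\beta}|\le2e^{B(\ell\beta)}\qquad(|n|\le D^4).
\end{align}

\subsection{The terms of the wall-crossing formula}
For $s\ge s_0$ consider the additive function
$$\omega_s(v)=\frac{s\,d(v)-m(v)}{s-x_0}=d(v)+\frac{x_0d(v)-m(v)}{s-x_0}.$$
For a rank zero class $w$ of slope $s$ we write $\omega(w)=\omega_s(w)$. By Lemmas~\ref{rank0} and~\ref{walls}, a non-zero term of (\ref{jump}) satisfies
\begin{align}\label{omega}
\omega(w_i)\ge s/3,\qquad\omega_s(v_0)\ge d(v_0)/3-O^*(1)\ge-O^*(1).
\end{align}

\begin{lem}\label{height}
Suppose $\Omega(w)\ne0$, $\ch_1(w)\in\sS$, the slope $s$ of $w$ is at least $s_0$, and $\omega(w)\le\frac52D$. Then $w$ is visible and $\hgt(w)\le\omega(w)+2\varrho$.
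\end{lem}
\begin{proof}
Let $p=p(w)$. On the twist of slope $z$, the quantity $m-x_0d$ equals
$$F(z)=pz^2/2-j(w)-x_0pz.$$
We have $F(s_0)<0$, and $F'\ge ps_0/4$ on $[s_0,\infty)$. Let $z^*>s_0$ be the zero of $F$. By convexity,
$$pz^*\le ps-F(s)/(s-x_0)=\omega(w).$$
For a class $w(S,\beta,n)$ with $S\in\sS$ we have $d=H\beta+O^*(1)$ and $m=-n+O^*(1)$. So some twist of slope $z^*+O^*(1)$ has $(\beta,n)\in\uU$. For this twist $H\beta\le\omega(w)+O^*(1)$.
\end{proof}

Call a term of (\ref{WCF}) \emph{$r$-split} if at least two of the numbers $\omega_s(v_0),\omega(w_1),\dots,\omega(w_k)$ are at least $r$. By convention every term is $0$-split.

\begin{lem}\label{term}
Let $(\beta,n)\in\uU$ with $H\beta\le2D$ and $\|\beta\|,|n|\le D^3$. Put $v=v(\beta,n)$. Then (\ref{WCF}) has at most $e^{O^*(1)}$ non-zero terms. Consider an $r$-split term at $s$, and suppose that Proposition~\ref{ind} is known in all heights up to $\omega_s(v)-r+\varrho M^{11}\le D$. Then the absolute value of the term is at most
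$$\exp\bigl(B(\omega_s(v))-\Gamma(r)+D^2M^{-20}\bigr).$$
\end{lem}
\begin{proof}
Note that $\omega_s(v)\le H\beta$. We expand $J_{s+}(v_0)$ further, in one of two ways.

Suppose first that $m(v_0)\ge x_0d(v_0)$ and that $v_0$ has no semistable object at $s_0$. Then $J_{s+}(v_0)$ is the sum of the jumps (\ref{jump}) at $s_0<s'\le s$, and $\omega_{s'}(v_0)\le\omega_s(v_0)$ for these $s'$.

Otherwise $m(v_0)\le x_0d(v_0)+O^*(s_0)$ by Lemma~\ref{walls}~(i). Then we write $J_{s+}(v_0)$ as a stable pair invariant minus the jumps at $s'>s$. Both $d(v_0)$ and $\omega_{s'}(v_0)$ are at most $\omega_s(v_0)+O^*(1)$.

Repeat this with each new class of rank $-1$. The integer $-p(v_0)$ increases each time, so the process stops after at most $3M^{10}$ rounds. It expresses $J_{s+}(v_0)$ as a combination of products $P_{n',\beta'}\prod\Omega(w'_i)$. Each has at most $3M^{10}$ rank zero factors, of slopes at least $s_0$, and
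$$H\beta'+\sum\omega(w'_i)\le\omega_s(v_0)+O^*(1).$$
By (\ref{omega}), every rank zero class met in (\ref{WCF}) or in this expansion has $0<d\le3D$ and $0<\omega\le\frac52D$. By Lemma~\ref{rank0} it has norm at most $D^3$. Hence the numbers of terms and the coefficients are at most $e^{O^*(1)}$.

By Lemma~\ref{height}, all factors have height at most $\omega_s(v)-r+\varrho M^{11}$. Bound them by (\ref{PTbound}) and (II), and add the exponents using (\ref{gain}). The errors total $O(\lambda\varrho M^{10})$, which is less than $D^2M^{-20}$.
\end{proof}

\subsection{The induction step for (II)}
Replace $w$ by a twist $w(S,\beta,n)$ such that $y=(\beta,n)\in\uU$ minimizes $\Phi$. Put $d=H\beta$ and $x=-n/d$.

Let $S'\in\sS$ with $\Omega(S',\beta,n)\ne0$, and put $u(S')=1-xH^2S'/d$. By Lemma~\ref{rank0} we have $xH^2S'/d\le\frac12+o(1)$. So $\frac13\le u(S')\le1$ and $d\ge\frac75s_0$.

Twisting $w(S',\beta,n)$ by $\pm H$ moves $y$ to a point $y^\pm$. It changes $\ell\beta$ by $\pm a(S')$, and $x$ by $\pm u(S')+O^*(1/D)$. Since $\psi'$ is $\zeta$-Lipschitz,
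\begin{align}\label{Phi}
\bigl|\Phi(y^\pm)-\Phi(y)\mp u(S')\,\xi(S')\bigr|\le\zeta,\qquad\xi(S')=\frac{a(S')}{u(S')}+\psi'(x).
\end{align}
Take $S'=S$. We have $y^+\in\uU$ and $\psi'(x_0)=-M^{11}$, so minimality forces $x>x_0+2$. Hence $y^\pm\in\uU$ for every $S'$ as above. Minimality now gives $|\xi(S)|\le3\zeta$.

If $a(S')>a(S)$ then $u(S')\le u(S)$, and similarly with the roles exchanged. So for $S'\ne S$ we have $|\xi(S')-\xi(S)|\ge\eta$, and $|\xi(S')|\ge97\zeta$. By (\ref{Phi}),
\begin{align}\label{lower}
\hgt(w(S',\beta,n))\le\hgt(w)-\zeta\qquad(S'\ne S).
\end{align}

Now apply (\ref{WCF}) at $y$, and put $R=s_0/M$. The non-zero terms are of three kinds.
\begin{itemize}
\item Linear terms with $\beta'=0$. One is $\pm(\chi_S-S\beta-n)\Omega(w)$. The others are covered by (\ref{lower}).
\item Linear terms with $0<H\beta'\le R$. If the divisor class is $S'$, then $-n'+S'\beta'\le x_0H\beta'$. So the point $(\beta_1,n_1)$ in (\ref{linear}) lies in $\uU$, and $-n_1/H\beta_1\ge x$. The rank zero factor therefore has height at most $\hgt(w)-\ell\beta'$. By (\ref{crude}) we have $|P_{n',\beta'}|\le\exp(CR\,H\beta'\log D)$.
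\item All other terms. These are $R/4$-split by (\ref{omega}).
\end{itemize}
On $[s_0/2,\infty)$ we have $B'\ge M^4s_0/4$. So by induction the terms of the first two kinds, other than that of $w$, sum to $o(e^{B(\hgt(w))})$. The same holds for the third kind by Lemma~\ref{term}, since $\omega_s(v)\le\hgt(w)+\varrho$ and $\Gamma(R/4)=D^2M^{-18}/32$.

Finally $\chi_S-S\beta-n\ge x_0s_0-O^*(D)>3$. Together with (\ref{PTbound}), this proves (II) for $w$.

\subsection{The induction step for (I)}
Fix an effective $\beta$ with $\ell\beta\le D$, and let $d=H\beta$. If $d\le EM^3$, then (I) follows from (\ref{crude}). So assume $d>EM^3$, and put
$$E'=EM,\quad s_1=EM^2,\quad W=E^2M^3,\quad\sS'=\{S\in\sS:H^2S\le d/s_1\}.$$
Call a quantity \emph{negligible} if its absolute value is at most
$$\exp\bigl(B(\ell\beta)-(1-o(1))\lambda E\bigr).$$
Since $\lambda E=WM$, this property survives multiplication by $\exp O(W\log D)$.

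Let $\sigma$ be the substitution $q^nQ^\gamma\mapsto q^{n-H\gamma}Q^\gamma$. On the exponents $(\gamma,n)$ of the classes $w(S,\gamma,n)$, twisting by $H$ acts as the operator
$$\tau_S=q^{-(HS^2+H^2S)/2}Q^{SH}\sigma.$$
Define
$$\Theta_S^0=\sum_{\gamma,n}(-1)^{\chi_S-S\gamma-1}(\chi_S-S\gamma-n)\,\Omega(S,\gamma,n)\,q^nQ^\gamma,\qquad\Theta_S^{i}=(1-\tau_S)^i\Theta_S^0.$$
Along a sequence of twists $\Omega$ is constant, and so is the sign, since $HS^2$ is even. The factor $\chi_S-S\gamma-n$ is quadratic, with second difference $H^2S$. So $\Theta_S^2$ is obtained by replacing this factor by $H^2S$, and $\Theta_S^3=0$. Put
\begin{align}\label{FS}
F_S=\Bigl(\sum_{H\gamma\le E'}Y_\gamma Q^\gamma\Bigr)\sum_{H\gamma\le E'}Z_\gamma\,q^{-S\gamma}Q^\gamma\Bigl(\Theta_S^0-\frac{S\gamma}{H^2S}\Theta_S^2\Bigr).
\end{align}

\begin{step}\label{s1}
Let $d-2E'\le H\gamma\le d$, $\|\gamma\|\le D^2$ and $n\le-W/2$. Then the coefficient of $q^nQ^\gamma$ in $L-\sum_{S\in\sS'}F_S$ is negligible.
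\end{step}
\begin{proof}
Both coefficients vanish for $n<-CD^2$. Otherwise apply (\ref{WCF}) to $P_{n,\gamma}$, allowing $d-3E'\le H\gamma\le d$. The terms with $k=1$, $S\in\sS'$ and $H\beta'\le E'$ have $s\ge s_1/2$, so they are linear. By (\ref{linear}), for each $S$ they add up to the coefficient of the second sum in (\ref{FS}).

Consider any other term. If $s\le2s_1$, then $\omega_s(v)\le d-W/8s_1=d-E'/8$. If $s>2s_1$, the term is $2E$-split by (\ref{omega}). In both cases it is negligible by Lemma~\ref{term}.

Now multiply by $Y$, which has no negative powers of $q$. The terms of $Y$ of degree $e>E'$ contribute at most $D^{Ce}\exp(B(\ell\beta)-\lambda e/3)$, by (\ref{PTbound}). This is negligible.
\end{proof}

Let $\bar F_S$, $\bar\Theta_S^i$, $\bar\tau_S$ be obtained from $F_S$, $\Theta_S^i$, $\tau_S$ by $q\leftrightarrow1/q$. Since $L$ is symmetric, Step~\ref{s1} holds for $n\ge W/2$ with $\bar F_S$ in place of $F_S$.

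For the next step we regard $Y_\gamma$ and $Z_\gamma$, for effective $\gamma$ with $0<H\gamma\le E'$, as indeterminates fixed by $\sigma$. The \emph{weight} of a monomial containing $Q^\gamma$ is $\ell\gamma$. Let $\rR$ be the completion, with respect to weight, of the $\mathbb{Q}[q^{\pm1}]$-algebra generated by
$$Y_\gamma Q^\gamma,\quad Z_\gamma Q^\gamma,\quad Q^{SH},\quad Q^{(S-S')H}\qquad(S,S'\in\sS',\ a(S)>a(S')).$$
Each generator has weight at least $\eta$. Its $H$-degree lies between $0$ and twice its weight. Let $\rR_+$ be the ideal of elements of positive weight.

Let $V_S$ be the free $\rR$-module on the symbols $\Theta_S^0,\Theta_S^1,\Theta_S^2$. Let $\tau_S$ act on it semilinearly by $\tau_S\Theta_S^i=\Theta_S^i-\Theta_S^{i+1}$. After inverting the monomials in $Q$, this defines an action of $\sigma$. Define $\bar V_S$ in the same way. Then $F_S\in V_S$ and $\bar F_S\in\bar V_S$.

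\begin{step}\label{s2}
There is an operator $\dD=\sum_{|j|\le O^*(1)}u_j\sigma^j$, with $u_j\in\rR$ and $\dD\equiv1$ modulo $\rR_+$, which kills $F_S$ and $\bar F_S$ for all $S\in\sS'$. The monomials of weight $e$ in the $u_j$ have $q$-exponent $O^*(e)$, and the absolute values of their coefficients sum to at most $2e^{Ee}$.
\end{step}
\begin{proof}
Say that $F\in V_S$ has \emph{level $i$} if
$$F=u\Theta_S^i+\sum_{i'>i}u_{i'}\Theta_S^{i'},\qquad u\in1+\rR_+,\quad u_{i'}\in\rR_+.$$
In that case $(1-\tau_S)u^{-1}F$ has level $i+1$, where level $3$ means zero. We use the same notion in $\bar V_S$. All $F_S$ and $\bar F_S$ have level $0$.

Up to powers of $q$ with exponent $O^*(1)$, we have
$$\tau_S=Q^{(S-S')H}\tau_{S'}=Q^{(S+S')H}\bar\tau_{S'}^{-1}.$$
So $(1-\tau_S)u^{-1}$ preserves level $0$ in every $\bar V_{S'}$, and in $V_{S'}$ when $a(S')<a(S)$. We can therefore kill the $F_S$ one after another, in decreasing order of $a(S)$, by three such factors each. Then we kill the images of the $\bar F_S$ in the same order. Let $\dD$ be the product of these $O^*(1)$ factors.

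The ratio of $q$-exponent to weight stays $O^*(1)$. Indeed a bound on this ratio is preserved by products and inverses, and $\sigma^{\pm1}$ increases it by at most two.

For the last claim, give a monomial of weight $e$ the norm $e^{-Ee}$. This defines an $\ell^1$-norm which is submultiplicative and $\sigma$-invariant. At the start, each $F_S-\Theta_S^0$, each $\bar F_S-\bar\Theta_S^0$ and each generator has norm at most $D^Ce^{-E\eta}$. Applying one factor multiplies the bound for the non-leading parts by at most a constant. As $E\eta\ge D^{1/2}$, these norms stay below $e^{-E\eta/2}$. Hence $\dD$ has norm at most $2$.
\end{proof}

Let $\dD'$ be the part of $\dD$ of weight at most $E'$. Substitute the actual rational functions $Y_\gamma$ and $Z_\gamma$ into it, and write
$$\dD'=\sum_{j,\gamma}u_{j,\gamma}(q)Q^\gamma\sigma^j,\qquad\Pi(q)=\prod_{1\le k\le2E'}(1-q^k)^2.$$
Let $e=\ell\gamma>0$. By Step~\ref{s2} and (\ref{crude}), the Laurent coefficients of $u_{j,\gamma}$ of order up to $D^3$ are bounded by
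\begin{align}\label{ubound}
2\exp\bigl(Ee+Ce(e+1)\log D\bigr)\le e^{\lambda e/2}.
\end{align}
By the description of the poles in Section~\ref{sec:wall}, each $\Pi u_{j,\gamma}$ is a Laurent polynomial. Its exponents are $O(E'^2)=o(W)$, and its norm is at most $e^W$. Let $f$ be the coefficient of $Q^\beta$ in $\Pi\dD'L$, that is,
\begin{align}\label{f}
f=\sum_{j,\gamma}\Pi\,u_{j,\gamma}\,q^{-jH(\beta-\gamma)}L_{\beta-\gamma}.
\end{align}
It is a Laurent polynomial with exponents $O(D^2)$.

\begin{step}\label{s3}
The norm $\|f\|$ is negligible.
\end{step}
\begin{proof}
Let $n\le-W$. The factors in front of $L_{\beta-\gamma}$ in (\ref{f}) shift exponents by $o(W)$. So by Step~\ref{s1}, the coefficient of $q^n$ in $f$ differs by a negligible amount from that of $q^nQ^\beta$ in $\sum_S\Pi\dD'F_S$.

In the module of Step~\ref{s2} we have $\dD'F_S=(\dD'-\dD)F_S$. Thus $\dD'F_S$ is a finite combination of the $\Theta_S^i$ with monomials of weight between $E'-O^*(1)$ and $O(E')$. After substitution, the coefficient in question is a combination of invariants $\Omega(S,\beta-\gamma,n')$ with
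$$\ell\gamma\ge E'/2,\qquad|H\gamma|=O(E'),\qquad n'\le-W/2.$$
The absolute values of its coefficients sum to $\exp O(W)$. Each point $(\beta-\gamma,n')$ lies in $\uU$, and $\psi$ vanishes there. So each non-zero invariant has height at most $\ell\beta-E'/2$, and is negligible by (II).

The case $n\ge W$ is the same, using $\bar F_S$ and expansions in $1/q$. Finally, (\ref{moment}) and the Leibniz rule give $|(q\partial_q)^kf(1)|\le\exp O(W\log D)$ for $k\le2W$. This is negligible since $B(\ell\beta)\ge\lambda E$. We conclude by Lemma~\ref{lagrange}.
\end{proof}

Since $\dD'\equiv1$ modulo $\rR_+$, equation (\ref{f}) gives
$$L_\beta=f/\Pi-\sum_{j,\ \ell\gamma\ge\eta}u_{j,\gamma}\,q^{-jH(\beta-\gamma)}L_{\beta-\gamma}.$$
Expand this in powers of $q$ up to order $d^2$. The coefficients of $f/\Pi$ are negligible by Step~\ref{s3}. By induction $\|L_{\beta-\gamma}\|\le\exp(B(\ell\beta)-\lambda\,\ell\gamma)$. By (\ref{ubound}), the sum therefore contributes at most $D^Ce^{-\lambda\eta/2}e^{B(\ell\beta)}$. This proves (I) for $\beta$, and completes the proof of Proposition~\ref{ind}.

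\subsection{Proof of Theorem~\ref{growth}}
Taking $D=2d$ in (I) gives $\|L_\beta\|\le e^{\lambda D}\le\exp(Cd^{2-\epsilon})$. The bound for $P_{n,\beta}$ follows from $Z=Z^0L$. The norm $\|\cdot\|$ is submultiplicative and $d^{2-\epsilon}$ is superadditive, so the coefficients of $\log L$ obey a bound of the same form. M\"obius inversion in (\ref{GV}) then gives the bound for $f_\beta$.

For (ii), fix $S$ and put $p=H^2S$. By Lemma~\ref{rank0} we may assume that $\Omega(w)\ne0$ and that $j=j(w)$ is large. Take $D=4\sqrt{pj}$, and twist $w$ to have slope $\sqrt{2j/p}+O(1)$. Then $\omega(w)=(1+o(1))\sqrt{2pj}$, so $\hgt(w)\le D$ by Lemma~\ref{height}. By (II) we have $|\Omega(w)|\le\exp(D^{2-\epsilon})$. The theorem follows on replacing $\epsilon$ by $\epsilon/2$. \qed

\section{A bound for Gromov-Witten invariants}\label{sec:GW}
This section is independent of the previous ones, and has its own notation.

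\subsection{Degrees of cones}
Let $Y$ be an integral Deligne-Mumford stack of dimension $n$ with projective coarse space. Let $\lL$ be a nef divisor class on $Y$, and let $K\ge1$. Call a vector bundle $F$ on a closed substack \emph{bounded} if its rank is at most $K$ and the twisted bundles $F\langle K\lL\rangle$ and $F^\vee\langle K\lL\rangle$ are nef.

On the bundle of lines $\PP(F\oplus\oO)$, put $\xi=c_1(\oO(1))+(K+1)\lL$. Both $\xi$ and $\xi-\lL$ are nef. For a pure dimensional cone $\mathsf{C}\subset F$ define
$$\deg\mathsf{C}=\xi^{\dim\mathsf{C}}\cdot[\PP(\mathsf{C}\oplus\oO)].$$

\begin{lem}\label{cones}
Put $K'=(n+1)(3K^2)^n$. Assume that all bundles below are bounded, and that $\mathsf{C}\subset F$ is an integral cone.

(i) The normal cone of the zero locus of a section of $F$ on $Y$ has degree at most $(K+1)^n\lL^n$. Here it suffices that $F^\vee\langle K\lL\rangle$ is nef.

(ii) The closure of the image of $\mathsf{C}$ under a bundle map $F\to F'$ has degree at most $\deg\mathsf{C}$.

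(iii) For an exact sequence $0\to F''\to F'\to F\to0$, the preimage of $\mathsf{C}$ in $F'$ has degree at most $K'\deg\mathsf{C}$.

(iv) Suppose that $\mathcal{H}$ and $\lL-\mathcal{H}$ are nef, and that $0^![\mathsf{C}]$ has dimension $a$. Then $|\mathcal{H}^a\cdot0^![\mathsf{C}]|\le K'\deg\mathsf{C}$.
\end{lem}
\begin{proof}
(i) Scale the section to infinity. Its graph degenerates to the closure of the normal cone plus an effective cycle.

(ii) Resolve the linear projection from $\PP(\mathsf{C}\oplus\oO)$. Then $\xi-\xi'$ is effective and both classes are nef. Moreover $\xi$ has degree at least one on the general fiber.

(iii), (iv) Put $\tilde F=F^\vee\langle(K+1)\lL\rangle$, and define $\tilde F''$ similarly. The two numbers are the integrals over $\PP(\mathsf{C}\oplus\oO)$ of
$$\sum_{i\le n}s_i(\tilde F'')\,\xi^{\dim\mathsf{C}-i},\qquad\mathcal{H}^a\sum_{i\le n}(-1)^ic_i(\tilde F)\,\xi^{\operator{rk}F-i},$$
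where $s_i$ is the complete symmetric function of the Chern roots. Schur classes of nef bundles are non-negative~\cite[Chapter~8]{Laz}. So, against products of nef classes, $s_i$ and $c_i$ lie between $0$ and $c_1^i$. Finally $3K^2\lL-c_1$ is nef.
\end{proof}

\subsection{Proof of Proposition~\ref{GWbound}}
Embed $X'=X\times\PP^3$ into $\PP^R$ by $H\boxtimes\oO(1)$. Put $e=d+3(2g-2+3d)$, so that $2g+3\le e=O(N)$. Let $(\pi,f)$ be the universal stable map over $\Mbar_g(\PP^R,e)$. Put
$$h=f^*\oO(1),\qquad A=\omega_\pi\otimes h^3,\qquad\lL=\pi_*(c_1(A\otimes h)^2),\qquad\mathcal{H}=\pi_*(c_1(h)^2).$$
For $k\ge3$, the bundle $A^k$ is relatively very ample and $\pi_*A^k$ is nef~\cite[Section~4.3]{FP}. Hence $A$, $\mathcal{H}$ and $\lL-\mathcal{H}$ are nef. Let $Y$ be the closure of the locus of maps with smooth domain. It is integral of dimension $O(N)$.

\begin{sstep}\label{g1}
We have $\lL^{\dim Y}\cdot[Y]\le N^{CN}$.
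\end{sstep}
\begin{proof}
On the universal curve over $\Mbar_{g,e}$, let $\Sigma$ be the sum of the marked sections. Put $\psi=\sum\psi_i$. There is an exact sequence
$$0\to\pi_*\oO(\Sigma)\to\mathcal{V}=\pi_*(\oO(\Sigma)|_{2\Sigma})\to(\pi_*\omega_\pi(\Sigma))^\vee.$$
The Chern roots of $\mathcal{V}^\vee$ are $0$ and the $\psi_i$. Both $\mathcal{V}^\vee$ and $\pi_*\omega_\pi(\Sigma)$ are nef. So $z=c_1(\oO(1))$ and $\lL'=\kappa_1+\psi+z$ are nef on $\mathcal{P}=\PP(\oO\oplus\mathcal{V}^{\oplus R})$.

Intersection numbers of $\psi$ classes with $O(N)$ marked points are at most $N^{CN}$ by~\cite[Proposition~1.2]{Agg}. Replacing each $\kappa_1$ by an extra insertion $\tau_2$ does not decrease them. Thus the top self-intersection of $\lL'$ is at most $N^{CN}$.

Let $\mathcal{Z}\subset\mathcal{P}$ be the closure of the subbundle $\PP(\oO\oplus\pi_*\oO(\Sigma)^{\oplus R})$ over the smooth curves. It is a component of the zero locus of a section of $\oO(1)\otimes((\pi_*\omega_\pi(\Sigma))^\vee)^{\oplus R}$. By Lemma~\ref{cones}~(i) with $K=1$, its $\lL'$-degree is at most $N^{CN}$. Sending $R$ rational functions to the map $[1:f_1:\dots:f_R]$ defines a dominant, generically finite map $\mathcal{Z}\dashrightarrow Y$.

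Take a smooth complete curve through a general point of $\mathcal{Z}$. After a finite cover, it carries a family $T$ of stable maps and a family $T'$ of stable pointed curves. These are birational surfaces with canonical singularities, and $f$ is given on $T'$ by sections of $\Sigma+\pi^*z$. The degree of $\lL$ on the curve is therefore
$$\operatorname{vol}_T(\omega_\pi+4h)\le\operatorname{vol}_{T'}(\omega_\pi+4\Sigma+4\pi^*z)\le\bigl(\omega_\pi(\Sigma)+3(\Sigma+\pi^*\psi)+4\pi^*z\bigr)^2,$$
since the last class is nef. The right hand side is at most $CN$ times the degree of $\lL'$.

Now work on a projective variety dominating $\mathcal{Z}$ and $Y$ generically finitely. There the curve classes $\lL^i\lL'^j$ are limits of multiples of general complete intersection curves. So we may replace the factors $\lL$ by $CN\lL'$ one at a time.
\end{proof}

Suppose that $X'$ is cut out by $c$ forms of degree $\delta$, and let $\mathcal{N}$ be its normal bundle. Let $\eE$ be one of
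$$\oO(\delta)^{\oplus c},\quad T_{\PP^R},\quad\mathcal{N},\quad T_{X'},\quad T_X.$$
In the last three cases we work over the substack of maps to $X'$. We omit $f^*$ from the notation.

On each component of a fiber we have $\deg A\ge\max(1,\deg h)$. So for any fixed bundle $\eE'$ on the target, $R^1\pi_*(\eE'\otimes A^k)=0$ once $k$ exceeds a constant independent of $g$ and $e$. Fix such a large $k$, and put
$$U=\pi_*A^k,\qquad\mathcal{Q}=(A^k\otimes\pi^*U^\vee)/\oO.$$
Then $R\pi_*\eE$ is represented by the complex of vector bundles
$$F_0(\eE)=\pi_*(\eE\otimes A^k)\otimes U^\vee\longrightarrow F_1(\eE)=\pi_*(\eE\otimes\mathcal{Q}).$$
Both terms are exact in $\eE$.

\begin{sstep}\label{g2}
The bundles $F_i(\eE)$ are bounded, with $K=N^C$.
\end{sstep}
\begin{proof}
The ranks are polynomial in $N$. It remains to bound the Harder-Narasimhan slopes, after pulling back to any smooth complete curve, by $N^C\deg\lL$ in absolute value.

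Fix $k'\ge0$ and a bundle $\eE'$ on the target. Embed $\eE'$ as a subbundle in a sum of copies of some $\oO(c')$. A line subbundle $\mathcal{M}\subset\pi_*(\eE'\otimes A^{k'})$ gives a section of $A^{k'}\otimes h^{c'}\otimes\pi^*\mathcal{M}^{-1}$ which is non-zero on some component of the surface. Intersecting its divisor with $A$ gives $\deg\mathcal{M}\le(k'+c')\deg\lL$. This also holds on all finite covers, so
\begin{align}\label{mumax}
\mu_{\max}(\pi_*(\eE'\otimes A^{k'}))\le C\deg\lL.
\end{align}
If $\eE$ is globally generated, then $\pi_*(\eE\otimes A^k)$ is a quotient of a sum of copies of $U$, and so is nef. Hence $F_0(\eE)$ is bounded in the first three cases. The bundle $F_0(T_{X'})$ is the kernel of $F_0(T_{\PP^R})\twoheadrightarrow F_0(\mathcal{N})$. Its maximal slope and its degree are therefore bounded, and so it is bounded. The bundle $F_0(T_X)$ is a direct summand of it.

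The Koszul embedding $\mathcal{Q}\subset A^{2k}\otimes\pi^*\wedge^2U^\vee$ and (\ref{mumax}) bound $\mu_{\max}(F_1(\eE))$. A semistable quotient of $F_1(\eE)$ either receives a non-zero map from $F_0(\eE)$, or is a quotient of $R^1\pi_*\eE$. In the second case its dual embeds into $\pi_*(\eE^\vee\otimes\omega_\pi)$, and (\ref{mumax}) applies. This bounds $\mu_{\min}(F_1(\eE))$.
\end{proof}

\begin{sstep}
We have $|\GW_{g,\beta}|\le N^{CN}$.
\end{sstep}
\begin{proof}
Let $\mathsf{M}=\Mbar_g(X,\beta)$, and let $\mathfrak{M}$ be the stack of prestable curves. Write the cycle of the relative intrinsic normal cone
$$\mathfrak{C}_{\mathsf{M}/\mathfrak{M}}\subset h^1/h^0(R\pi_*T_X)$$
as $\sum m_i[\mathfrak{C}_i]$. By~\cite{BF}, $\GW_{g,\beta}$ is the degree of $\sum m_i\,0^![\mathfrak{C}_i]$.

Let $\mathsf{M}'$ be the stack of stable maps in $\mathsf{M}$ together with an embedding $\varphi$ of the domain into $\PP^3$, of degree $e-d$, with $H^1(\varphi^*\oO(1))=0$. The map $\mathsf{M}'\to\mathsf{M}$ is smooth, say of relative dimension $a$. It is surjective, since we can take $\varphi^*\oO(1)=(\omega\otimes f^*\oO_X(3H))^3$.

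We have $\mathsf{M}'\subset Y$, and $Y$ is smooth over $\mathfrak{M}$ along $\mathsf{M}'$. The equations of $X'$ give a section of $F_0(\oO(\delta)^{\oplus c})$ on $Y$, and $\mathsf{M}'$ is open in its zero scheme. The normal cone of $\mathsf{M}'$ in $Y$ lies in $\pi_*\mathcal{N}\subset F_0(\mathcal{N})$. Its quotient by $\pi_*T_{\PP^R}$ is
$$\mathfrak{C}_{\mathsf{M}'/\mathfrak{M}}\subset[\pi_*\mathcal{N}/\pi_*T_{\PP^R}]=h^1/h^0(R\pi_*T_{X'}).$$
This stack is smooth and surjective over $\mathfrak{C}_{\mathsf{M}/\mathfrak{M}}$. So over each $\mathfrak{C}_i$ there is a component of the normal cone, of multiplicity $m_i$. Let $\mathsf{C}_i\subset F_0(\mathcal{N})$ be its closure, and $V_i\subset Y$ its support. By Lemma~\ref{cones}~(i) and Steps~\ref{g1} and~\ref{g2},
$$\sum m_i\deg\mathsf{C}_i\le N^{CN}.$$

Take the preimage of $\mathsf{C}_i$ in $F_0(T_{\PP^R})$, and apply the differential to it. The image lies in $F_1(T_{X'})$. Project it to $F_1(T_X)$, and let $\mathsf{C}'_i$ be the closure. Lemma~\ref{cones}~(ii) and (iii) give $\deg\mathsf{C}'_i\le N^{CN}\deg\mathsf{C}_i$.

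These operations compute the connecting map $\pi_*\mathcal{N}\to R^1\pi_*T_{X'}$, followed by the projection. So $[\mathsf{C}'_i/F_0(T_X)]$ is a component of the pullback of $\mathfrak{C}_i$ along the proper map $V_i\to\mathsf{M}$, and it dominates $\mathfrak{C}_i$. Here we use that stabilization does not change $R\pi_*T_X$. By the projection formula,
$$\mathcal{H}^a\cdot0^![\mathsf{C}'_i]=b_i\deg0^![\mathfrak{C}_i],$$
where $b_i$ is the degree of $\mathcal{H}^a$ on the general fiber.

A dense open part of this fiber is a scheme of embeddings, with a quasi-finite map to the Chow variety of $\PP^R$. The class $\mathcal{H}$ is the pullback of the hyperplane class of the Chow variety. So $b_i\ge1$. Lemma~\ref{cones}~(iv) now gives
$$|\GW_{g,\beta}|\le N^{CN}\sum m_i\deg\mathsf{C}'_i\le N^{CN}.\qedhere$$
\end{proof}

\end{document}
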